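\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheoremstyle{paper}{6pt}{6pt}{\normalfont}{}{\bfseries}{.}{.5em}{}
\theoremstyle{paper}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}

\title[Sharp rank bounds for random symmetric matrices]
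{Sharp rank exponents and sparse singularity bounds for random symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
Consider an $n\times n$ real symmetric random matrix $A$ with independent
entries above the diagonal, none of which has an atom larger than
$\beta\in(0,1)$, and with an arbitrary diagonal independent of them.
For fixed $\beta$, we prove that
\[
 \Prob[\rank(A)\le n-k]\le\beta^{\min\{nk-k^2/2,\ (n+k)^2/8\}-o(n^2)}.
\]
The exponent is sharp when $k$ is proportional to $n$. It gives the large
deviation rate for the rank of $G(n,p)$ for every fixed $p\in(0,1)$, with a
phase transition at $k=n/5$. We also prove that
\[
 \Prob[\rank(A)\le n-k]\le e^{-c(1-\beta)nk},\qquad 1\le k\le n,
\]
whenever $1-\beta\ge C\log(n)/n$, where $c,C>0$ are absolute constants.
In particular, the adjacency matrix of $G(n,p)$ is singular with
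probability $e^{-\Theta(pn)}$ for $C\log(n)/n\le p\le1/2$.
Both results sharpen the bound $2e^{-c_\beta nk}$ of Liang, Yu, and Yu.
For matrices with all entries independent, we obtain the sharp bound
$\beta^{nk-o(n^2)}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the lower tail of the rank of a real symmetric random
matrix. For $\beta\in(0,1)$, call such a matrix \emph{$\beta$-admissible}
if its entries above the diagonal are independent, none of them takes any
single value with probability greater than $\beta$, and the diagonal, whose
joint law is arbitrary, is independent of them.
Liang, Yu, and Yu proved in~\cite[Theorem~1.1]{LYY} that every
$\beta$-admissible $n\times n$ matrix $A$ satisfies
\begin{equation}\label{eq:LYY}
 \Prob[\rank(A)\le n-k]\le2e^{-c_\beta nk},\qquad 1\le k\le n,
\end{equation}
with an unspecified constant $c_\beta>0$.
Our first result finds the exact exponent when $k$ is proportional to $n$.
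Let
\[
 I(n,k)=\min\Bigl\{nk-\frac{k^2}2,\ \frac{(n+k)^2}8\Bigr\},
 \qquad 0\le k\le n.
\]

\begin{theorem}\label{thm:sharp}
Fix $\beta\in(0,1)$ and $\varepsilon>0$. If $n$ is sufficiently large in
terms of $\beta$ and $\varepsilon$, then every $\beta$-admissible
$n\times n$ matrix $A$ satisfies
\[
 \Prob[\rank(A)\le n-k]\le\beta^{I(n,k)-\varepsilon n^2},
 \qquad 1\le k\le n.
\]
\end{theorem}

The two terms in $I(n,k)$ correspond to two ways of forcing corank $k$:
a set of $k$ zero rows, or a zero principal block of size $(n+k)/2$.
The first prescribes fewer entries when $k<n/5$, and the second when
$k>n/5$.

Our second result covers every corank and allows $\beta$ to tend to one.

\begin{theorem}\label{thm:sparse}
There are absolute constants $c,C>0$ with the following property.
If $n\ge2$ and $(1-\beta)n\ge C\log(n)$, then every $\beta$-admissible
$n\times n$ matrix $A$ satisfies
\[
 \Prob[\rank(A)\le n-k]\le e^{-c(1-\beta)nk},\qquad 1\le k\le n.
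\]
\end{theorem}

For fixed $\beta$, the hypothesis excludes only finitely many $n$, so
Theorem~\ref{thm:sparse} implies~\eqref{eq:LYY}.
The Erd\H os--R\'enyi graph $G(n,p)$ gives matching lower bounds for both
theorems.

\begin{corollary}\label{cor:graphs}
Let $A_G$ be the adjacency matrix of $G(n,p)$.
\begin{enumerate}
\item[(a)] For fixed $p,\kappa\in(0,1)$,
\[
 \lim_{n\to\infty}\frac1{n^2}\log\Prob[\rank(A_G)\le(1-\kappa)n]
 =I(1,\kappa)\log\max\{p,1-p\}.
\]
\item[(b)] For $n\ge2$, $C\log(n)/n\le p\le1/2$, and $1\le k\le n$,
\[
 e^{-2pnk}\le\Prob[\rank(A_G)\le n-k]\le e^{-cpnk}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bounds are Theorems~\ref{thm:sharp} and~\ref{thm:sparse} with
$\beta=\max\{p,1-p\}$. In (b), $k$ given vertices are isolated with
probability at least $(1-p)^{nk}\ge e^{-2pnk}$.

For (a), let $\Gamma$ be the empty graph if $p\le1/2$. Otherwise let it be a
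complete multipartite graph with $O(\sqrt n)$ parts of size $O(\sqrt n)$.
Then $\rank(A_\Gamma)=O(\sqrt n)$, and on all but $O(n^{3/2})$ pairs the
graphs $G$ and $\Gamma$ agree with probability $\beta$.
Put $k=\lceil\kappa n\rceil+\rank(A_\Gamma)$.
If they agree on all pairs meeting a given set of $k$ vertices, or on all
pairs inside a given set of $\lceil(n+k)/2\rceil$ vertices, then
$\rank(A_G-A_\Gamma)\le n-k$, and so $\rank(A_G)\le(1-\kappa)n$.
The likelier of these two events has probability
$\beta^{I(1,\kappa)n^2+o(n^2)}$.
\end{proof}

Taking $p=1/2$ shows that, for fixed $\alpha\in(0,1)$, the number of
labelled graphs on $n$ vertices with rank at most $\alpha n$ is
\[
 2^{(\max\{\alpha^2/2,\ \alpha/2-\alpha^2/8\}+o(1))n^2}.
\]
The hypothesis of Theorem~\ref{thm:sparse} is needed, up to the value of
$C$, because $G(n,p)$ has an isolated vertex with high probability when
$pn\le\frac12\log(n)$.

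The tools behind Theorem~\ref{thm:sharp} also apply without symmetry.

\begin{theorem}\label{thm:independent}
Fix $\beta\in(0,1)$ and $\varepsilon>0$, and let $n$ be sufficiently large in
terms of them. If the $n\times n$ matrix $M$ has independent real entries
with largest atoms at most $\beta$, then
\[
 \Prob[\rank(M)\le n-k]\le\beta^{nk-\varepsilon n^2},\qquad 1\le k\le n.
\]
\end{theorem}

For Rademacher entries, this probability is conjectured to be
$(1/2+o(1))^{nk}$ for all $k$; see~\cite[Section~1.1]{HKSS}, and
\cite{SongWang}, where the conjecture is attributed to Vu.
Theorem~\ref{thm:independent} confirms it when $k/n$ is bounded away from
zero.

\begin{remark*}
We do not determine the sharp exponent for $k=o(n)$. In that range,
Theorem~\ref{thm:sparse} is optimal up to the constant $c$ for
$\beta\ge1/2$, but we make no such claim as $\beta\to0$.
\end{remark*}

\subsection{Background}

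For independent Rademacher entries, Kahn, Koml\'os, and Szemer\'edi showed
in~\cite{KKS} that singularity is exponentially unlikely.
The exact rate was found by Tikhomirov in~\cite{Tikhomirov}, and the full
asymptotics by Hu, Song, and Wu in~\cite{HSW}.
A corank bound $e^{-cnk}$ was obtained by Rudelson in~\cite{Rudelson} for
$k\le c\sqrt n$, by Hunter, Kwan, Sauermann, and Sawhney in~\cite{HKSS} for
all $k$, and by Polavarapu in~\cite{Polavarapu} under an atom bound alone.
For Bernoulli entries, the exact corank exponent was found by Jain, Sah, and
Sawhney in~\cite{JSS} for fixed $k$, and by Song and Wang
in~\cite{SongWang} for $k=o(\sqrt{\log(n)})$.

In the symmetric case, nonsingularity with high probability is due to
Costello, Tao, and Vu~\cite{CTV}, and the exponential bound to Campos,
Jenssen, Michelen, and Sahasrabudhe~\cite{CJMS}.
Two recent preprints of OpenAI~\cite{OpenAI1,OpenAI2} give the exact
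singularity rate for symmetric sign matrices, uniform or with a fixed bias.
Their main theorems concern $k=1$.
For larger corank, the bound $e^{-cnk}$ was proved by Han in~\cite{Han} for
subgaussian entries and $k\le c\sqrt n$, and then in the
form~\eqref{eq:LYY}. We know of no earlier sharp exponent for $k/n$
bounded away from zero and one.
The two patterns behind $I(n,k)$ are the extremal ones in the matching
theorem of Erd\H os and Gallai~\cite{EG} and in Meshulam's theorem on linear
spaces of symmetric matrices of bounded rank~\cite{Meshulam}.

For sparse graphs, Costello and Vu proved in~\cite{CostelloVu} that $A_G$ is
invertible with high probability when
$(1+\varepsilon)\log(n)/n\le p\le1/2$, and the threshold was refined by
Basak and Rudelson in~\cite{BR}. Sharp sparse singularity estimates for
independent entries were obtained by Litvak and Tikhomirov in~\cite{LT}.
We know of no earlier bound $e^{-cpn}$ in the symmetric case with $p\to0$.

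\subsection{Proof ideas}

Suppose that $A$ has corank $k$, and take an invertible principal block $B$
of size $r=n-k$. The pairwise products of the remaining columns
$x_1,\ldots,x_k\in\R^r$ under the form $B^{-1}$ are entries of $A$.
The main step for Theorem~\ref{thm:sharp} is
Proposition~\ref{prop:isotropic}. After $o(n^2)$ bits are revealed, each
$x_j$ is confined to few translates of a subspace on which $B^{-1}$ has rank
$o(n)$. This subspace is close to a member $W$ of a list of $e^{o(n^2)}$
\emph{containers} that does not depend on $B$.
If $B^{-1}$ vanishes on $W$ and $w=\dim(W)$, then the restriction of $B$ to
$W^\perp$ has corank $w$. This is a smaller instance of the same problem,
and it leads to the exponent
\[
 k^2/2+k(r-w)+I(r-w,w),\qquad 0\le w\le r/2.
\]
The minimum is at an endpoint, and the endpoints give the two terms
of $I(n,k)$.

Containers for the discrete cube (Lemma~\ref{lem:cube}) are essentially due
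to OpenAI~\cite[Sections~3--4]{OpenAI1}. There the reverse Minkowski theorem
is used to pass to subspaces of small height, and these are covered by a
short list after minimizing height plus a distance penalty.
We claim no novelty for that statement or strategy. We include a complete
proof, in which the minimizers are counted differently, through their
projection matrices and random characters. We then transfer the containers
to arbitrary real entries.

For Theorem~\ref{thm:sparse}, we follow the division into thin and thick
subspaces and the common auxiliary block of~\cite[Sections~3--4]{LYY}.
That argument loses a factor exponential in $n$ in choosing index sets,
which is too much when $(1-\beta)k$ is small. We recover this factor by
building the auxiliary entries from random walks and shortening their
running time. Lemma~\ref{lem:time} shows that this gains a large constant in
each row, together with a factor exponential in $(1-\beta)k$.
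A single estimate, Proposition~\ref{prop:thick}, then handles all coranks,
including corank one.

\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$, and logarithms are natural.
For a matrix $M$, the column space is $V_M$, and $M_{J\times K}$ is the
submatrix with rows $J$ and columns $K$. The empty matrix counts as
invertible. The \emph{support} of a subspace of $\R^N$ is the set of
coordinates that do not vanish identically on it.
For a symmetric matrix $Q$ and a subspace $W$, let $Q|_W$ be the bilinear
form $x^TQy$ on $W$. Its corank is the dimension of its radical
$\{x\in W:Qx\in W^\perp\}$.

For subspaces $U,V$, let
\[
 \partial(U,V)=\dim(U)-\dim(U\cap V)=\dim(U+V)-\dim(V).
\]
This quantity increases with $U$, does not increase when a linear map is
applied to both spaces, and satisfies
\begin{gather*}
 \partial(U,W)\le\partial(U,V)+\partial(V,W),\qquad
 \partial(U,V\cap W)\le\partial(U,V)+\partial(U,W),\\
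 \partial(U+V,W)\le\partial(U,W)+\partial(V,W).
\end{gather*}

A random variable is \emph{$(\beta,q)$-discrete} if it takes at most $q$
values, each with probability at most $\beta$. Let $\cM(\beta,q)$ be the
class of symmetric matrices, of any size, with deterministic diagonal and
independent $(\beta,q)$-discrete entries above it.

\subsection{Organization}

Section~\ref{sec:prelim} contains the tools.
In Section~\ref{sec:isotropic} we derive Theorem~\ref{thm:sharp} from
Proposition~\ref{prop:isotropic}. That proposition and
Theorem~\ref{thm:independent} are proved in Section~\ref{sec:containers}.
In Section~\ref{sec:reduction} we derive Theorem~\ref{thm:sparse} from
Proposition~\ref{prop:thick}, whose proof occupies Section~\ref{sec:thick}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic tools}

The first lemma goes back to Odlyzko~\cite{Odlyzko}. It holds because
$\dim(V)$ suitable coordinates determine a point of $y+V$.

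\begin{lemma}[Odlyzko bound]\label{lem:odlyzko}
If $x\in\R^N$ has independent coordinates with largest atoms at most
$\beta$, then $\Prob[x\in y+V]\le\beta^{N-\dim(V)}$ for every subspace $V$
and every $y\in\R^N$.
\end{lemma}

The next facts are in~\cite[Theorem~2.9 and Corollary~2.10]{KLS}; see
also~\cite[Lemma~2.3]{LYY}.

\begin{lemma}[Principal submatrices]\label{lem:principal}
A real symmetric matrix of rank $r$ has an invertible $r\times r$ principal
submatrix. If $B$ is symmetric and invertible, then every index set $J$ lies
in a set $K$ such that $|K|\le2|J|$ and $B_{K\times K}$ is invertible.
\end{lemma}

Thus, if a symmetric $n\times n$ matrix has corank $k$, one of $\binom nk$
simultaneous permutations of its rows and columns brings it to the form
\begin{equation}\label{eq:schur}
 \begin{pmatrix}B&X\\X^T&(a_{ij})_{i,j\in[k]}\end{pmatrix},
 \qquad \det(B)\ne0,\qquad x_i^TB^{-1}x_j=a_{ij}\quad(i,j\in[k]),
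\end{equation}
where $x_1,\ldots,x_k$ are the columns of $X$. The equations say that the
Schur complement vanishes.

Every subspace of $\R^N$ of codimension $\ell$ has an \emph{echelon basis}
$(f_j)_{j\notin K_0}$. By this we mean that $K_0\subseteq[N]$ has size $\ell$
and each $f_j-e_j$ is supported on $K_0$, where $e_j$ is the $j$-th standard
basis vector.

\begin{lemma}[Finite supports]\label{lem:finite}
For every positive integer $q$, the law of a random variable with largest
atom at most $\beta$ is a mixture of $(\beta+1/q,q)$-discrete laws.
Hence the law of a $\beta$-admissible matrix is a mixture of laws from
$\cM(\beta+1/q,q)$.
\end{lemma}

\begin{proof}
Realize the variable as $f((U+J)/q)$, where $f$ is its quantile function and
$U,J$ are independent and uniform on $(0,1)$ and $\{0,\ldots,q-1\}$.
Condition on $U$. A level set of $f$ is an interval of length at most
$\beta$, so it contains at most $\beta q+1$ of the $q$ points $(U+j)/q$.
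For a matrix, do this for each entry above the diagonal, and condition on
the diagonal.
\end{proof}

We use the decoupling inequality~\cite[Lemma~4.7]{CTV} in the following
standard form, obtained by taking the alternating sum of the four resulting
equations.

\begin{lemma}[Decoupling]\label{lem:decoupling}
Let $x\in\R^N$ have independent coordinates, let $x'$ be an independent
copy, and let $J\subseteq[N]$. Write $x-x'=y+z$, with $z$ supported on $J$
and $y$ on its complement. For every symmetric $Q$ and every $a\in\R$,
\[
 \Prob[x^TQx=a]^4\le\Prob[y^TQz=0].
\]
\end{lemma}

\subsection{Lattices and heights}

Lattices need not have full rank, and $\det(\Lambda)$ is the covolume of
$\Lambda$ in its span. The reverse Minkowski theorem of Regev and
Stephens-Davidowitz~\cite[Theorem~1.2]{RSD} states that
$\sum_{y\in\Lambda}e^{-\pi t^2\|y\|_2^2}\le3/2$, with $t=10(\log(d)+2)$,
if all sublattices of $\Lambda\subset\R^d$ have determinant at least one.
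Rescaling gives the following count.

\begin{lemma}[Short vectors]\label{lem:minkowski}
Suppose that every sublattice $\Lambda'$ of a lattice $\Lambda\subset\R^d$
satisfies $\det(\Lambda')\ge\lambda^{\rank(\Lambda')}$. Then $\Lambda$ has at
most $\frac32\exp\bigl(100\pi(\log(d)+2)^2R^2/\lambda^2\bigr)$ vectors of
norm at most $R$.
\end{lemma}

A subspace $W\subseteq\R^d$ is \emph{rational} if integer vectors span it.
Its logarithmic height is $\hgt(W)=\log\det(W\cap\Z^d)$, with
$\hgt(\{0\})=0$. Let $P_W$ be the orthogonal projection onto $W$.
We need three standard facts; see~\cite{Schmidt}.
The number $e^{2\hgt(W)}$ is a positive integer, we have
$\hgt(W^\perp)=\hgt(W)$, and
\begin{equation}\label{eq:quotient}
 \det\bigl(P_{W^\perp}(W'\cap\Z^d)\bigr)=e^{\hgt(W')-\hgt(W)}
 \qquad\text{for rational }W\subseteq W'.
\end{equation}
For rational $V\supseteq W$, every sublattice $\Lambda'$ of
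$P_{W^\perp}(V\cap\Z^d)$ has finite index in the lattice
in~\eqref{eq:quotient} with $W'=W+\Span(\Lambda')\subseteq V$.
The right-hand side is therefore a lower bound for $\det(\Lambda')$.

\subsection{A comparison with random walks}

Let $\zeta(t)$ be the continuous-time simple random walk on $\Z$ at time
$t$, so that $\E e^{i\theta\zeta(t)}=e^{-t(1-\cos\theta)}$.
For a non-constant, finitely supported random variable $\xi$ with independent
copy $\xi'$, let $c_\xi$ be $\xi-\xi'$ conditioned to be nonzero.
Let $\mu_{\xi,t}$ be the law of $c_\xi\zeta(t)$, with independent factors.
The following is a variant of~\cite[Lemma~2.5]{LYY}, which builds
on~\cite{CJMSLeast}.

\begin{lemma}[Comparison]\label{lem:comparison}
Let $X\in\R^m$ have independent, finitely supported coordinates with largest
atoms at most $1-p$. Let $\eta$ have independent coordinates with laws
$\mu_{X_j,p/2}$. For every fixed matrix $M$ and vector $y$,
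\[
 \Prob[MX=y]\le\Prob[M\eta=0].
\]
\end{lemma}

\begin{proof}
Let $\phi_j,\psi_j$ be the characteristic functions of $X_j,\eta_j$.
Since $\Prob[X_j\ne X_j']\ge p$, Jensen's inequality gives
\[
 |\phi_j(\theta)|\le e^{-(1-|\phi_j(\theta)|^2)/2}
 \le e^{-(p/2)\E[1-\cos(\theta c_{X_j})]}\le\psi_j(\theta).
\]
For a standard Gaussian vector $g$, we have
\[
 \Prob[MX=y]=\lim_{s\to\infty}\E_g\Bigl[e^{-is\langle g,y\rangle}
 \prod_j\phi_j\bigl(s(M^Tg)_j\bigr)\Bigr].
\]
Take absolute values and compare with the same formula for
$\Prob[M\eta=0]$.
\end{proof}

The next lemma measures the effect of changing $t$. A gain exponential in
the dimension, as in (a), was introduced in~\cite[Proposition~2.1]{HKSS};
we obtain it by integration by parts. Part (b) uses the sumset argument of
Hal\'asz~\cite{Halasz}, as in~\cite{KKS,TaoVu}, and (c) is a bound of
Littlewood--Offord type. The phase $\alpha$ will let us treat coupled rows
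and columns.

\begin{lemma}[Change of time]\label{lem:time}
Let $v_1,\ldots,v_m$ span a real vector space of dimension $d$, and suppose
that $s$ of them are nonzero. For $\alpha\in\R^m$, let
\[
 F(t)=\E\bigl[e^{i\langle\alpha,\zeta\rangle}
 \mathbf 1_{\{\zeta_1v_1+\dots+\zeta_mv_m=0\}}\bigr],
\]
where $\zeta_1,\ldots,\zeta_m$ are independent copies of $\zeta(t)$.
Then $F$ is positive, and:
\begin{enumerate}
\item[(a)] $(1+2t)^{d/2}F(t)$ is nonincreasing for $t\ge0$;
\item[(b)] $F(L^2t)\le(L^{-1}+L^2e^{-ts/2})F(t)$ for $t>0$ and odd $L\ge3$;
\item[(c)] $F(t)\le(1+2ts)^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda=\{z\in\Z^m:\sum_jz_jv_j=0\}$. The group $\Z^m/\Lambda$ is free
abelian of rank at least $d$, so the annihilator $T$ of $\Lambda$ in
$(\R/2\pi\Z)^m$ is a connected torus of dimension at least $d$.
With normalized Haar measure,
\[
 F(t)=\int_{\alpha+T}e^{-t\Psi(\theta)}\,d\theta,
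 \qquad\Psi(\theta)=\sum_{j=1}^m(1-\cos\theta_j).
\]
If $v_j\ne0$, then $\theta_j$ is uniformly distributed on the circle.

For (a), let $\Pi$ be the orthogonal projection onto the tangent space of
$T$. The Laplacian and gradient along $\alpha+T$ satisfy
\[
 \Delta\Psi=\sum_j\Pi_{jj}\cos\theta_j\ge d-\Psi,\qquad
 \|\nabla\Psi\|_2^2\le\sum_j\sin^2\theta_j\le2\Psi.
\]
Integration by parts gives
$\int(\Delta\Psi)e^{-t\Psi}=t\int\|\nabla\Psi\|_2^2e^{-t\Psi}$.
Hence $dF(t)\le-(1+2t)F'(t)$, which proves (a).

For (b), let $G(u)$ be the measure of $\{\theta\in\alpha+T:\Psi\le u\}$.
The function $\sqrt{2\Psi(\theta)}=\|(e^{i\theta_j}-1)_j\|_2$ is even and
subadditive. Since $L$ is odd, an alternating sum of $L$ points of
$\alpha+T$ with $\Psi\le u/L^2$ is a point of $\alpha+T$ with $\Psi\le u$.
Kneser's inequality~\cite{Kneser} says that the sum of two nonempty compact
subsets of a torus, of measures $a$ and $b$, has measure at least
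$\min\{1,a+b\}$. Thus $G(u)\ge\min\{1,LG(u/L^2)\}$.
The mean of $\Psi$ is at least $s$, so for $u<s$ we have $G(u)<1$ and
$G(u/L^2)\le G(u)/L$. Using $F(t)=\int_0^\infty G(u)te^{-tu}\,du$, we get
\begin{align*}
 F(L^2t)&=\int_0^sG(u/L^2)te^{-tu}\,du
   +\int_{s/L^2}^\infty G(u)L^2te^{-L^2tu}\,du\\
 &\le L^{-1}F(t)+L^2e^{-ts/2}F(t).
\end{align*}

For (c), H\"older's inequality over the $s$ uniform coordinates gives
$F(t)\le\Prob[\zeta(ts)=0]$. Now apply (a) with $m=d=1$.
\end{proof}

The characteristic function of $\zeta(t)$ is positive, so its largest atom
is at zero. By (c), the largest atoms of $\zeta(t)$ and $\mu_{\xi,t}$ are at
most
\begin{equation}\label{eq:walk-atom}
 (1+2t)^{-1/2}\le e^{-t/2},\qquad 0\le t\le1/2.
\end{equation}

\section{Reduction to isotropic subspaces}\label{sec:isotropic}

The following proposition bounds the probability of the equations
in~\eqref{eq:schur} for a fixed block $B$. It is essential that $\cW$ does
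not depend on $Q$.

\begin{proposition}[Isotropic container bound]\label{prop:isotropic}
Fix $\beta,\gamma\in(0,1)$ and a positive integer $q$, and let $n$ be
sufficiently large in terms of them. Let $r,k\le n$, and let
$x_1,\ldots,x_k\in\R^r$ be independent vectors with independent
$(\beta,q)$-discrete coordinates. For $i\ne j$, let $S_{ij}\subset\R$ have at
most $q$ elements. There is a family $\cW$ of at most $e^{\gamma n^2}$
subspaces of $\R^r$, including $\{0\}$, such that every symmetric
$r\times r$ matrix $Q$ satisfies
\[
 \Prob[x_i^TQx_j\in S_{ij}\text{ for all }i\ne j]
 \le e^{\gamma n^2}\beta^{k(r-w(Q))},
\]
where $w(Q)=\max\{\dim(W):W\in\cW,\ \rank(Q|_W)\le\gamma n\}$.
\end{proposition}

The proof is given in Section~\ref{sec:containers}. Here we derive the sharp
exponent from it.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We first work in $\cM(\beta,q)$ with $q$ fixed. Fix $\eta\in(0,1)$, put
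$\gamma=\eta^2$, and let $n$ be large. For real $0\le s\le n$, let
$\Delta(s)$ be the supremum of
\[
 \Prob[\corank(A)=k]\,\beta^{-I(m,k)}
\]
over integers $0\le k\le m\le s$ and $m\times m$ matrices
$A\in\cM(\beta,q)$.

Take such $A,m,k$, and let $r=m-k$. Fix one of the at most $2^n$ block
decompositions in~\eqref{eq:schur}, and let $S_{ij}$ be the set of values of
$a_{ij}$. Given $B$ and $X$, the equations with $i<j$ hold with probability
at most $\beta^{\binom k2}$, and they fail unless
$x_i^TB^{-1}x_j\in S_{ij}$ for all $i\ne j$.
Since $B$ and $X$ are independent, Proposition~\ref{prop:isotropic} bounds
the probability of~\eqref{eq:schur} by
\begin{equation}\label{eq:recursion}
 e^{\gamma n^2}\beta^{\binom k2}\sum_{W\in\cW}\beta^{k(r-\dim(W))}
 \Prob[\det(B)\ne0,\ \rank(B^{-1}|_W)\le\gamma n].
\end{equation}

Fix $W\in\cW$, and let $w=\dim(W)$. The map $B^{-1}$ carries
$\{x\in W:B^{-1}x\in W^\perp\}$ onto $\{y\in W^\perp:By\in W\}$, so
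$B^{-1}|_W$ and $B|_{W^\perp}$ have the same corank $h$.
On the event in~\eqref{eq:recursion},
\begin{equation}\label{eq:h-range}
 w-\gamma n\le h\le\min\{w,r-w\}\le r/2.
\end{equation}
Let $(f_j)_{j\notin K_0}$ be an echelon basis of $W^\perp$, and condition on
the rows of $B$ indexed by $K_0$. Then $f_i^TBf_j$ equals $B_{ij}$ plus a
constant, so the matrix of $B|_{W^\perp}$ belongs to $\cM(\beta,q)$.
Therefore
\[
 \Prob[\corank(B|_{W^\perp})=h]\le\Delta(r)\beta^{I(r-w,h)}.
\]

The function $\varphi(h)=k^2/2+k(r-h)+(r-h)h/2$ is concave, with
\[
 \varphi(0)=mk-k^2/2,\qquad\varphi(r/2)=(m+k)^2/8.
\]
Hence $\varphi\ge I(m,k)$ on $[0,r/2]$. Also $I(a,h)\ge ah/2$ for
$0\le h\le a$. For $h$ as in~\eqref{eq:h-range}, it follows that
\[
 \frac{k^2}2+k(r-w)+I(r-w,h)
 \ge\varphi(h)-(w-h)\Bigl(k+\frac h2\Bigr)\ge I(m,k)-\gamma n^2.
\]
Summing over $h$, $W$, and the block decompositions gives
\begin{align*}
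 \Prob[\corank(A)=k]\,\beta^{-I(m,k)}
 &\le2^n(n+1)\beta^{-n/2}e^{2\gamma n^2}\beta^{-\gamma n^2}\Delta(m-k)\\
 &\le(e^3/\beta)^{\gamma n^2}\Delta(m-k).
\end{align*}
We use this bound when $k>\eta n$. When $k\le\eta n$, the left-hand side is
at most $\beta^{-\eta n^2}$, because $I(m,k)\le mk$.
Thus $\Delta(s)\le\beta^{-\eta n^2}$ for $s\le\eta n$, and otherwise
\[
 \Delta(s)\le\max\bigl\{\beta^{-\eta n^2},\
 (e^3/\beta)^{\gamma n^2}\Delta(s-\eta n)\bigr\}.
\]
At most $1/\eta$ iterations give $\Delta(n)\le(e^3/\beta^2)^{\eta n^2}$.

Now let $A$ be $\beta$-admissible. Choose $q$ with $\beta'=\beta+1/q<1$, and
apply the above with $\beta'$ in place of $\beta$. Since $I(n,\cdot)$ is
increasing on $[0,n]$ and bounded by $n^2$, Lemma~\ref{lem:finite} gives
\[
 \Prob[\corank(A)\ge k]
 \le n(e^3/\beta^2)^{\eta n^2}(\beta'/\beta)^{n^2}\beta^{I(n,k)}.
\]
The theorem follows by taking $q$ large and $\eta$ small in terms of
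$\beta,\varepsilon$.
\end{proof}

\section{Container bounds}\label{sec:containers}

We construct containers for the discrete cube, extend them to products of
finite sets of reals, and use them to prove
Proposition~\ref{prop:isotropic}.

\subsection{Counting stable subspaces}

Let $d$ be large, and put
\[
 \tau=2\log\log(d),\qquad\tau'=\log(d)/10.
\]
Call a rational subspace $W\subseteq\R^d$ \emph{stable} if
$\hgt(W)\le\tau d$ and
\[
 \hgt(W')\ge\hgt(W)-\tau'|\dim(W')-\dim(W)|
\]
for every rational $W'$ that contains $W$ or is contained in $W$.

\begin{lemma}[Number of stable subspaces]\label{lem:stable}
The number of stable subspaces of $\R^d$ is at most
$\exp\bigl(O(d^2(\log\log(d))^2/\log(d))\bigr)$.
\end{lemma}

\begin{proof}
Let $W$ be stable, $P=P_W$, and $m=\lceil20\tau d/\log(d)\rceil$.
We encode $P$ with $O(m\tau d)$ bits.

Apply~\eqref{eq:quotient} to $W$ and to $W^\perp$. By stability, both
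$P_{W^\perp}\Z^d$ and $P\Z^d$ satisfy the hypothesis of
Lemma~\ref{lem:minkowski} with $\lambda=d^{-1/10}$, and both have determinant
$e^{-\hgt(W)}$. Their orthogonal sum is $\Lambda=\Z^d+P\Z^d$. Thus
$G=\Lambda/\Z^d$ is a subgroup of $(\R/\Z)^d$ with
\[
 |G|=e^{2\hgt(W)}\le e^{2\tau d}\le d^{m/10}.
\]
Since $P$ is symmetric, $b(Pz,Pz')=z^TPz'\bmod1$, for $z,z'\in\Z^d$, is a
well-defined bilinear form $G\times G\to\R/\Z$.

List the invariant factors of $G$ in decreasing order, padded with ones, and
let $D$ be the $(m+1)$-st. Then $D^m\le|G|$, so $D\le d^{1/10}$, and
$G'=DG$ is generated by $m$ elements. The classes $g_i\in G'$ of the vectors
$DPe_i$ satisfy
\begin{equation}\label{eq:pairing}
 b(g_i,g_j)=D^2P_{ij}\bmod1.
\end{equation}

Write $\|\cdot\|$ for the Euclidean distance to zero in $\R/\Z$ or
$(\R/\Z)^d$, and let $M=\lfloor d^{1/10}\rfloor$. We claim that there are
homomorphisms $\chi_1,\ldots,\chi_{4m}:G'\to\R/\Z$ for which
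\[
 \mathcal B=\{g\in G':\|\chi_a(g)\|\le1/(2M)
 \text{ for at least }2m\text{ indices }a\}
\]
contains $g_1,\ldots,g_d$ and has size $e^{O(m)}$.
Take independent copies of $\chi(g)=\langle z,g\rangle$, where the
coordinates of $z\in\{0,\pm1\}^d$ are independent and symmetric, and each is
nonzero with probability $d^{-1/2}$.
The variance of $\langle z,DPe_i\rangle$ is at most $D^2d^{-1/2}$, so
Chebyshev's inequality gives $\Prob[\|\chi(g_i)\|>1/(2M)]\le4d^{-1/10}$.
Consequently,
\begin{equation}\label{eq:contains}
 \Prob[g_i\notin\mathcal B\text{ for some }i]
 \le d\,2^{4m}(4d^{-1/10})^{2m}<1/2.
\end{equation}

To bound $|\mathcal B|$, let $S=\{g\in G':\|g\|\le2d^{1/3}\}$.
Lemma~\ref{lem:minkowski}, applied to the two summands of $\Lambda$, gives
$|S|\le\exp(O(d^{13/15}\log^2(d)))\le e^m$.
For $g\in G'$, let $\nu(g)$ be the least integer $1\le a<M$ with $ag\in S$,
or $M$ if there is none. Distinct integers $u$ with $\|ug\|\le d^{1/3}$
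differ by at least $\nu(g)$, so at most $3M/\nu(g)$ of them lie in $(-M,M)$.
For every other integer $u$, the inequality $1-\cos(2\pi x)\ge8\|x\|^2$ gives
\[
 0\le\E e^{2\pi iu\chi(g)}\le e^{-8d^{-1/2}\|ug\|^2}\le e^{-8d^{1/6}}.
\]
The Fej\'er kernel $\sum_{|u|<M}(1-|u|/M)e^{2\pi iux}$ is nonnegative, and it
is at least $4M/\pi^2$ when $\|x\|\le1/(2M)$. Hence
\[
 \Prob\Bigl[\|\chi(g)\|\le\frac1{2M}\Bigr]
 \le\frac{\pi^2}{4M}\Bigl(\frac{3M}{\nu(g)}+2Me^{-8d^{1/6}}\Bigr)
 \le\frac8{\nu(g)}.
\]
Multiplication by $a$ on $G'$ has a kernel of size at most $a^m$. So, for
$a<M$, at most $|S|a^m$ elements have $\nu(g)=a$, and
\[
 \E|\mathcal B|\le2^{4m}\sum_{g\in G'}\Bigl(\frac8{\nu(g)}\Bigr)^{2m}
 \le2^{10m}\Bigl(|S|\sum_{a\ge1}a^{-m}+|G|M^{-2m}\Bigr)
 \le2^{10m}(2e^m+1).
\]
Markov's inequality and~\eqref{eq:contains} prove the claim.

Now record $D$ and the invariant factors of $G'$, and identify $G'$ with the
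corresponding product of cyclic groups. Record the restriction of $b$ to
$G'$, for which there are at most $|G'|^m$ choices, and the homomorphisms
$\chi_a$, for which there are $|G'|^{4m}$. These data have $e^{O(m\tau d)}$
possible values and determine $\mathcal B$. There are then $e^{O(md)}$
choices for $g_1,\ldots,g_d$, and by~\eqref{eq:pairing} we know $D^2P$
modulo one.

It remains to record the integer matrix $R$ for which $D^2P-R$ has entries
in $[-1/2,1/2)$. Since $|R_{ij}|\le2D^2|P_{ij}|$, we have
$\sum|R_{ij}|\le\sum R_{ij}^2\le4D^4d\le4d^{7/5}$.
There are at most $(2d^2+1)^{4d^{7/5}}\le e^{m\tau d}$ such matrices.
The recorded data determine $P$, and hence $W$.
\end{proof}

\subsection{Containers for product sets}

As explained in the introduction, the next lemma is essentially due to
OpenAI~\cite[Sections~3--4]{OpenAI1}.

\begin{lemma}[Containers for the cube]\label{lem:cube}
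Fix $\delta>0$, and let $d$ be sufficiently large. There is a family of at
most $e^{\delta d^2}$ subspaces of $\R^d$ with the following property.
For every rational subspace $V$, some member $W$ satisfies
$\partial(W,V)\le\delta d$, and each set $(y+V)\cap\{0,1\}^d$ is covered by
at most $e^{\delta d}$ translates of $W$.
\end{lemma}

\begin{proof}
Take the family of stable subspaces, which is small enough by
Lemma~\ref{lem:stable}. Given $V$, choose a rational $W$ minimizing
\[
 \Phi(W)=\hgt(W)+\tau\,\partial(V,W)+\tau'\,\partial(W,V).
\]
A minimizer exists because $\Phi$ takes finitely many values below any bound.
From $\Phi(W)\le\Phi(\{0\})\le\tau d$ we get $\hgt(W)\le\tau d$ and
$\partial(W,V)\le\tau d/\tau'\le\delta d$.
Adding or removing one dimension changes exactly one of $\partial(V,W)$ and
$\partial(W,V)$, and changes it by one. Since $\tau\le\tau'$, minimality
shows that $W$ is stable.

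If $W'$ is rational and $W\subseteq W'\subseteq V+W$, then $V+W'=V+W$, so
minimality gives $\hgt(W')-\hgt(W)\ge\tau(\dim(W')-\dim(W))$.
By~\eqref{eq:quotient}, Lemma~\ref{lem:minkowski} applies to
$P_{W^\perp}((V+W)\cap\Z^d)$ with $\lambda=\log^2(d)$.
This lattice therefore has $e^{O(d/\log^2(d))}$ vectors of norm at most
$\sqrt d$. For $z,z_0\in(y+V)\cap\{0,1\}^d$, the vector $P_{W^\perp}(z-z_0)$
is one of them. With $z_0$ fixed, it determines $z+W$.
\end{proof}

We need one container that serves many different product sets at once.

\begin{lemma}[Containers for real entries]\label{lem:containers}
Fix $\delta\in(0,1)$ and a positive integer $q$, and let $n$ be sufficiently
large in terms of them. Let $r,k\le n$, and let each of
$\Omega_1,\ldots,\Omega_k\subset\R^r$ be a product of $r$ sets of size at
most $q$. There is a family $\cW$ of at most $e^{\delta n^2}$ subspaces of
$\R^r$, including $\{0\}$, such that every subspace $V\subseteq\R^r$ can be
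assigned $W(V)\in\cW$ and subspaces $E_1(V),\ldots,E_k(V)$ for which:
\begin{enumerate}
\item[(i)] $\partial(W(V),V)\le\delta n$, and
$\partial(E_j(V),W(V))\le\delta n$ for all $j$;
\item[(ii)] each set $\Omega_j\cap(y+V)$ is covered by at most
$e^{\delta n}$ translates of $E_j(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=qn$. Using one indicator coordinate for each possible value of each
entry, we find linear maps $T_j:\R^d\to\R^r$ with
$\Omega_j\subseteq T_j(\{0,1\}^d)$. Let $\mathcal S$ be the family from
Lemma~\ref{lem:cube} with parameter $\delta^2/(2q^2)$.
Let $\cW$ consist of all sums of at most $1/\delta$ spaces $T_jU$ with
$j\in[k]$ and $U\in\mathcal S$. Then
$|\cW|\le(1+ne^{\delta^2n^2/2})^{1/\delta}\le e^{\delta n^2}$.

Given $V$, let $V_j$ be the span of $\Z^d\cap T_j^{-1}(V)$.
Let $U_j\in\mathcal S$ be its container, and put $E_j(V)=T_jU_j$.
Two points of $\{0,1\}^d$ that $T_j$ maps into $y+V$ differ by an element of
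$V_j$, which gives (ii). Since $T_jV_j\subseteq V$, we also have
$\partial(E_j(V),V)\le\partial(U_j,V_j)\le\delta^2n$.

Start with $W=\{0\}$. While some $j$ has $\partial(E_j(V),W)>\delta n$,
replace $W$ by $W+E_j(V)$. This stops within $1/\delta$ steps, and the final
space $W(V)$ satisfies (i).
\end{proof}

Suppose that $x_j\in\Omega_j$ has independent coordinates with largest atoms
at most $\beta$. Combining (i) and (ii) with Lemma~\ref{lem:odlyzko}, we
obtain
\begin{equation}\label{eq:container-mass}
 \Prob[x_j\in y+V]\le(e/\beta)^{\delta n}\beta^{r-\dim(W(V))}
 \qquad\text{for all }V\text{ and }y.
\end{equation}

\subsection{Proof of the isotropic container bound}

\begin{proof}[Proof of Proposition~\ref{prop:isotropic}]
Let $t=\lceil2/\gamma\rceil$. We will choose an integer $u\ge t$ large, and
then $\delta>0$ small with $(t+3)\delta\le\gamma/2$, so that
$\eta=2t/u+u\delta$ is as small as needed in terms of $\beta,\gamma,q$.
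Apply Lemma~\ref{lem:containers} with $\Omega_j$ the set of values of $x_j$.
This defines $\cW$.

Fix $Q$, and partition $[k]$ into blocks $J_1,\ldots,J_u$ of size at most
$2n/u$. Call $(x_j)\in\prod_j\Omega_j$ a \emph{solution} if
$x_i^TQx_j\in S_{ij}$ for all $i\ne j$. For a solution, define
\[
 V_a=\{y:x_i^TQy=0\text{ for all }i\in J_a\},\qquad
 W_a=W(V_a),\qquad U_a=W_a\cap V_a.
\]
There is a set $\mathcal A\subseteq[u]$ with $|\mathcal A|\le t$ such that
$W_*=\bigcap_{a\in\mathcal A}W_a$ satisfies
\begin{equation}\label{eq:saturated}
 \partial(W_*,W_b)\le n/t\qquad\text{for all }b\in[u].
\end{equation}
Indeed, start with $\mathcal A=\varnothing$ and $W_*=\R^r$, and repeatedly
add an index violating~\eqref{eq:saturated}. Each addition lowers
$\dim(W_*)$ by more than $n/t$.

Since $\partial(W_a,V_a)\le\delta n$, at most $\delta n$ of the equations
defining $V_a$ suffice to cut out $U_a$ inside $W_a$. Let $K\subseteq[k]$
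consist of their indices, for all $a\in[u]$, together with the blocks $J_a$
for $a\in\mathcal A$. Then $|K|\le\eta n$. The \emph{record} of the solution
is
\[
 (W_a)_{a\in[u]},\qquad\mathcal A,\qquad K,\qquad(x_i)_{i\in K},\qquad
 (x_i^TQx_j)_{i\in K,\ j\notin K}.
\]
There are at most $e^{u\delta n^2}2^{u+n}q^{2\eta n^2}$ records.
A record determines $V_a$ for $a\in\mathcal A$, and $U_b$ for every
$b\in[u]$.

Fix the record of some solution, and let $j\in J_b\setminus K$.
In every solution with this record, $x_j$ lies in a known translate of $V_a$
for each $a\in\mathcal A$. It also lies in $(QU_b)^\perp$, since
$U_b\subseteq V_b$. By Lemma~\ref{lem:containers}(ii), it lies in one of at
most $e^{t\delta n}$ known translates of
\[
 R_j=(QU_b)^\perp\cap\bigcap_{a\in\mathcal A}E_j(V_a).
\]
By Lemma~\ref{lem:containers}(i) and~\eqref{eq:saturated},
\[
 \partial(R_j,U_b)\le\partial(R_j,W_*)+\partial(W_*,W_b)+\partial(W_b,U_b)
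 \le t\delta n+n/t+\delta n.
\]
The space $R_j\cap U_b$ lies in the radical of $Q|_{R_j}$, so the same bound
holds for $\rank(Q|_{R_j})$. Restricting a form to a subspace of codimension
one lowers its rank by at most two. Since $\partial(W(R_j),R_j)\le\delta n$,
\[
 \rank(Q|_{W(R_j)})\le\rank(Q|_{R_j})+2\delta n
 \le(t+3)\delta n+n/t\le\gamma n.
\]
Thus $\dim(W(R_j))\le w(Q)$. By~\eqref{eq:container-mass}, the random vector
$x_j$ lies in one of the known translates with probability at most
$e^{t\delta n}(e/\beta)^{\delta n}\beta^{r-w(Q)}$.

Multiply over $j\notin K$ and sum over the records. The probability of a
solution is at most
\[
 e^{u\delta n^2}2^{u+n}q^{2\eta n^2}\cdot
 e^{t\delta n^2}(e/\beta)^{\delta n^2}\beta^{-\eta n^2}\cdot\beta^{k(r-w(Q))}.
\]
Since $\delta\le t\delta\le u\delta\le\eta$, the factor in front of
$\beta^{k(r-w(Q))}$ is at most $e^{\gamma n^2}$ when $\eta$ is small and $n$
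is large.
\end{proof}

\begin{remark*}
Take $r=k=n$, Rademacher coordinates, $S_{ij}=\{0\}$, and $Q$ the identity.
Then $w(Q)\le\gamma n$, so there are at most $2^{o(n^2)}$ Hadamard matrices
of order $n$. This may be compared with the bound $2^{(1-c)n^2/2}$ of
Ferber, Jain, and Zhao in~\cite{FJZ}.
\end{remark*}

\subsection{Independent entries}

\begin{proof}[Proof of Theorem~\ref{thm:independent}]
As in the proof of Theorem~\ref{thm:sharp}, Lemma~\ref{lem:finite} reduces
the problem to $(\beta,q)$-discrete entries with $q$ fixed. Let $t$ be a
large integer, and apply Lemma~\ref{lem:containers} to the columns of $M$
with $\delta=t^{-2}$.

Suppose that $\rank(M)\le n-k$. Put $V_0=V_M$, $V_{i+1}=V_i+W(V_i)$, and
$w_i=\dim(W(V_i))$. Some $0\le i<t$ has $w_{i+1}\le w_i+n/t$.
The space $V=V_{i+1}$ has dimension at most $n-k+n/t$.
It is spanned by $W(V_0),\ldots,W(V_i)$ and $s$ columns of $M$, where
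$s\le n-k$ and $s\le\dim(V)-w_i$. Hence
\begin{equation}\label{eq:independent}
 \dim(W(V))\le n-k-s+2n/t.
\end{equation}
There are at most $2^n|\cW|^t\le2^ne^{n^2/t}$ choices for these containers
and column indices. Fix one, and reveal the $s$ columns, which determines
$V$. If~\eqref{eq:independent} holds, then by~\eqref{eq:container-mass} the
other $n-s$ columns all lie in $V$ with probability at most
\[
 (e/\beta)^{\delta n^2}\beta^{(n-s)(k+s)-2n^2/t}.
\]
Since $(n-s)(k+s)=nk+s(n-k-s)\ge nk$, taking $t$ large completes the proof.
\end{proof}

\section{Reduction to thick subspaces}\label{sec:reduction}

We turn to Theorem~\ref{thm:sparse}. In this section and the next,
$p\in(0,1)$ may depend on the dimension, and $B$ is an $N\times N$ matrix in
$\cM(1-p,q)$ with $N\ge2$. All constants are absolute; in particular, they do
not depend on $q$. A hypothesis $pN\ge C\log(N)$ with $C$ large forces $N$ to
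be large.

\begin{proposition}[Thick subspace bound]\label{prop:thick}
There are constants $\varepsilon\in(0,1/2)$ and $C_{\ref*{prop:thick}}$ such
that the following holds when $pN\ge C_{\ref*{prop:thick}}\log(N)$.
Let $\cL\subseteq\R^N$ be a fixed subspace of dimension
$1\le\ell\le\varepsilon N$. Let $y\in\R^N$ have independent, finitely
supported coordinates, at least $(1-\varepsilon)N$ of which have largest atom
at most $1-p$. Call a subspace $V$ \emph{thick} if
$\sup_x\Prob[y\in x+V]\ge e^{-\varepsilon pN}$. Then
\[
 \Prob[\det(B)\ne0,\ B\cL^\perp\text{ is thick}]\le2e^{-pN\ell/200}.
\]
\end{proposition}

We postpone the proof to Section~\ref{sec:thick}.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $p=(1-\beta)/2$ and $q=\lceil1/p\rceil$. By Lemma~\ref{lem:finite}, we
may assume that $A\in\cM(1-p,q)$. Fix $k\ge1$ and a block decomposition
in~\eqref{eq:schur}. Let $N=n-k$, and let $P_k$ be the probability that $B$
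is invertible and the equations in~\eqref{eq:schur} hold.
We show that $P_k\le C_0^ke^{-c_0pnk}$ for constants $c_0,C_0>0$.

If $k>\varepsilon n/2$, conditioning on $B$ and $X$ gives
$P_k\le(1-p)^{\binom k2}\le e^{-\varepsilon pnk/8}$.
Otherwise $N\ge n/2$ and $k\le\varepsilon N$, and
Proposition~\ref{prop:thick} applies when $C$ is large.

Suppose that $2\le k\le\varepsilon n/2$. Split $[k]=J_1\sqcup J_2$ into sets
of size at least $k/3$, and let $\cL=\Span(x_j:j\in J_2)$.
If $\dim(\cL)<k/6$, then at least $k/6$ of these vectors lie in the span of
the preceding ones. By Lemma~\ref{lem:odlyzko}, this has probability at most
$2^ke^{-pNk/12}$. Otherwise, fix these vectors and all the $a_{ij}$.
Given $B$, the equations confine each $x_i$ with $i\in J_1$ to a translate of
$(B^{-1}\cL)^\perp=B\cL^\perp$. Apply Proposition~\ref{prop:thick} with
$y=x_i$ for each $i\in J_1$. By independence,
\[
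 P_k\le2^ke^{-pNk/12}+2ke^{-pNk/1200}+e^{-\varepsilon pNk/3}.
\]

For $k=1$, apply Lemma~\ref{lem:decoupling} to $x_1$ with
$|J|=\lfloor\varepsilon N\rfloor$. Averaging over $B$ with Jensen's
inequality gives $P_1^4\le\Prob[\det(B)\ne0,\ y^TB^{-1}z=0]$.
Here $B,y,z$ are independent, and the coordinates of $x_1-x_1'$ have largest
atoms at most $1-p$. For fixed $z\ne0$, the equation says that
$y\in B\cL^\perp$ with $\cL=\Span(z)$. Therefore
\[
 P_1^4\le(1-p)^{\lfloor\varepsilon N\rfloor}+2e^{-pN/200}+e^{-\varepsilon pN}.
\]

This proves the bound on $P_k$ in all cases. For large $C$, a union bound
over the block decompositions gives
\[
 \Prob[\corank(A)\ge k]\le\sum_{j\ge k}\bigl(C_0ne^{-c_0pn}\bigr)^j
 \le e^{-c_0pnk/2}.
\]
We may thus take $c=c_0/4$.
\end{proof}

\section{Thick subspaces and completion of the proof}\label{sec:thick}

We first exclude normal spaces with small support. We then prove two
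estimates for an auxiliary block with independent entries, and combine them
to obtain Proposition~\ref{prop:thick}.

\subsection{Normal spaces with small support}

\begin{lemma}[Small supports]\label{lem:support}
There are constants $\delta\in(0,1/6)$ and $C_{\ref*{lem:support}}$ such that
the following holds when $pN\ge C_{\ref*{lem:support}}\log(N)$.
Let $\cL$ be a fixed subspace of dimension $1\le\ell\le\delta N$.
With probability at least $1-e^{-pN\ell/8}$, every subspace $U$ with
$BU\subseteq\cL$ and $\dim(U)\ge\ell/2$ has support of size greater than
$\delta N$.
\end{lemma}

\begin{proof}
Let $(f_j)_{j\notin K_0}$ be an echelon basis of $\cL^\perp$.
If $BU\subseteq\cL$, then $U$ is orthogonal to every $Bf_j$.
Fix a possible support $S$ of size $1\le s\le\delta N$, and condition on the
principal block of $B$ indexed by $S\cup K_0$. For $j\notin S\cup K_0$, let
$y_j\in\R^S$ be the restriction of $Bf_j$ to $S$. These vectors are
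independent and have independent coordinates with largest atoms at most
$1-p$.

Some $s$ of the $y_j$ span the same space $Y$ as all of them. Fix their
indices and values. If a subspace $U$ as in the statement has support $S$,
then $Y^\perp\subseteq\R^S$ has dimension at least $\ell/2$ and contains a
vector with no zero coordinate. For such $Y$, Lemmas~\ref{lem:odlyzko},
\ref{lem:comparison}, and~\ref{lem:time}(c) show that each remaining $y_j$
lies in $Y$ with probability at most
\[
 \min\{e^{-p\ell/2},(1+ps)^{-1/2}\}\le e^{-p\ell/4}e^{-\min\{ps,1\}/8}.
\]
At least $N/2$ vectors remain, so the failure probability is at most
\[
 e^{-pN\ell/8}\sum_{1\le s\le\delta N}(eN/s)^{2s}e^{-N\min\{ps,1\}/16}.
\]
Choose $\delta$ with $2\delta\log(e/\delta)\le1/32$. The terms with $ps>1$
are then at most $e^{-N/32}$, and the others are at most
$(e^2N^2e^{-pN/16})^s$. Both bounds are at most $1/N$ when
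$C_{\ref*{lem:support}}$ is large.
\end{proof}

\subsection{The auxiliary block}

Fix nonzero reals $c_{ij}$ for $i,j\in[m]$, and let
$Z(t)=(c_{ij}\zeta_{ij})$, where the $\zeta_{ij}$ are independent copies of
$\zeta(t)$. The first estimate follows the argument
of~\cite[Claims~2.2--2.3]{HKSS}, keeping track of $t$.

\begin{lemma}[Corank of the auxiliary block]\label{lem:block-corank}
If $0<t\le1/2$ and $tm\ge16$, then
\[
 \Prob[\corank(Z(t))=h]\le8^me^{-tmh/16},\qquad 0\le h\le m.
\]
\end{lemma}

\begin{proof}
Let $Z_i(t)$ be the $i$-th column of $Z=Z(t)$. For a subspace $V$ of
codimension $h$, let $\rho(V)=\max_i\Prob[Z_i(t)\in V]$.
By revealing $m-h$ columns that span $V_Z$, we see that the spaces with
$\rho(V)<e^{-tm/16}$ contribute at most $2^me^{-tmh/16}$.

Now fix $V$ with $\rho(V)\ge e^{-tm/16}$, and let $i$ attain the maximum.
Let $s=\lceil m/2\rceil$, and let $Y_1,\ldots,Y_s$ be copies of $Z_i(t/2)$,
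independent of one another and of $Z$. Lemma~\ref{lem:time}(a), applied in
$\R^m/V$, gives
\[
 \Prob[Y_1\in V]\ge\Bigl(\frac{1+2t}{1+t}\Bigr)^{h/2}\rho(V)
 \ge e^{th/4}\rho(V).
\]
By~\eqref{eq:walk-atom} and Lemma~\ref{lem:odlyzko}, $Y_1$ lies in a given
space of dimension at most $m/2$ with probability at most
$e^{-tm/8}\le\rho(V)/2$. So $Y_1,\ldots,Y_s$ are linearly independent
elements of $V$ with probability at least $(e^{th/4}\rho(V)/2)^s$.
If this happens and $V_Z=V$, then some $m-h-s$ columns of $Z$ complete them
to a basis of $V$, and at least $s$ other columns lie in $V$. Hence
\[
 \Prob[V_Z=V]\Bigl(\frac{e^{th/4}\rho(V)}2\Bigr)^s
 \le\rho(V)^s\sum_{K\subseteq[m]}
 \Prob\bigl[\Span\bigl(Y_1,\ldots,Y_s,(Z_j(t))_{j\in K}\bigr)=V\bigr].
\]
For fixed $i$ and $K$, the probabilities on the right sum to at most one over
$V$. These spaces therefore contribute at most $m2^{m+s}e^{-tmh/8}$.
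Adding the two contributions proves the lemma.
\end{proof}

\begin{lemma}[Gain for a coupled system]\label{lem:gain}
Let $\Theta_1,\Theta_2$ be real matrices with $m$ rows. Suppose that one of
them has rank at least $d$, and that one of them has at least $s$ nonzero
rows. Let
\[
 \pi(t)=\Prob[Z(t)\Theta_2=0,\ Z(t)^T\Theta_1=0].
\]
For odd $L\ge3$ and $t_1=p/(2L^2)$,
\[
 \pi(p/2)\le e^{-pdm/10}\bigl(L^{-1}+L^2e^{-t_1s/2}\bigr)^{m/2}\pi(t_1).
\]
\end{lemma}

\begin{proof}
The arrays $\zeta\in\Z^{m\times m}$ for which $Z^T\Theta_1=0$ form a
subgroup. Its indicator is $\int e^{i\langle\alpha,\zeta\rangle}\,d\alpha$,
where the integral is over its annihilator. Since the rows of $\zeta$ are
independent,
\[
 \pi(t)=\int\prod_{a=1}^mF_{a,\alpha}(t)\,d\alpha.
\]
Here $F_{a,\alpha}$ is the positive function of Lemma~\ref{lem:time}, with
phase the $a$-th row of $\alpha$, and with $v_j$ equal to $c_{aj}$ times the
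$j$-th row of $\Theta_2$. There is a similar formula with rows and columns
exchanged, which involves $\Theta_1$.

Apply Lemma~\ref{lem:time}(a) to each factor, using the matrix of rank at
least $d$. Since $(1+p/L^2)/(1+p)\le e^{-2p/5}$, we get
$\pi(p/2)\le e^{-pdm/5}\pi(t_1)$.
Part (b), used with the matrix having at least $s$ nonzero rows, gives
$\pi(p/2)\le(L^{-1}+L^2e^{-t_1s/2})^m\pi(t_1)$.
Take the geometric mean of the two bounds.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:thick}]
Let $\delta$ be as in Lemma~\ref{lem:support}, and put
\[
 L=2^{15}+1,\qquad t_1=\frac p{2L^2},\qquad
 \varepsilon=\min\Bigl\{\frac\delta{50},\frac1{384L^2}\Bigr\}.
\]
We take $C_{\ref*{prop:thick}}$ large in terms of $\delta,L,\varepsilon$.
Call a subspace $V$ of codimension $\ell$ \emph{spread} if every subspace of
$V^\perp$ of dimension at least $\ell/2$ has support of size greater than
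$\delta N$. For invertible $B$, we have $(B\cL^\perp)^\perp=B^{-1}\cL$.
By Lemma~\ref{lem:support}, it suffices to prove
$\Prob[\mathcal E]\le e^{-pN\ell/200}$, where $\mathcal E$ is the event that
$B$ is invertible and $B\cL^\perp$ is thick and spread.

Let $\sigma$ be the product law whose $j$-th factor is $\mu_{y_j,p/2}$ if
$y_j$ has largest atom at most $1-p$, and the point mass at zero otherwise.
Conditioning on the latter coordinates of $y$ and applying
Lemma~\ref{lem:comparison} shows that $\sigma(V)\ge e^{-\varepsilon pN}$ for
thick $V$. By~\eqref{eq:walk-atom} and Lemma~\ref{lem:odlyzko}, every subspace
$W$ satisfies
\begin{equation}\label{eq:sigma}
 \sigma(W)\le e^{-p((1-\varepsilon)N-\dim(W))/4}.
\end{equation}

Fix an echelon basis $(f_j)_{j\notin K_0}$ of $\cL^\perp$. Suppose that
$\mathcal E$ holds, and let $V=B\cL^\perp$. Starting from $W=V$, pass to a
proper subspace $W'$ of $W$ whenever there is one with
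$\sigma(W')>(1-1/N)\sigma(W)$. The final space has
$\sigma(W)\ge(1-1/N)^N\sigma(V)\ge e^{-\varepsilon pN}/4$.
For every subspace $T$ that does not contain $W$, we then have
\[
 \sigma(W\setminus T)\ge\sigma(W)/N\ge e^{-2\varepsilon pN}.
\]
In particular, \eqref{eq:sigma} gives $\dim(W)\ge(1-9\varepsilon)N$, so $V$ is
spanned by $W$ and at most $9\varepsilon N$ of the vectors $Bf_j$.
By Lemma~\ref{lem:principal}, their indices and $K_0$ lie in a set $K$ with
$|K|\le20\varepsilon N$ and $B_{K\times K}$ invertible.
The space $S=\Span(Bf_j:j\in K\setminus K_0)$ is determined by
$F=B_{[N]\times K}$, and $V=W+S$. Consequently,
\begin{equation}\label{eq:escape}
 \sigma(V\setminus T)\ge e^{-2\varepsilon pN}
 \qquad\text{for every subspace }T\text{ with }S\subseteq T\subsetneq V.
\end{equation}

Now fix $K\supseteq K_0$ with $|K|\le20\varepsilon N$, and a value of $F$ for
which $B_{K\times K}$ is invertible. Let $\mathcal V$ be the family of spread
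subspaces $V\supseteq S$ of codimension $\ell$ that
satisfy~\eqref{eq:escape}. If $T\supseteq S$ has codimension $\ell+u$ with
$u\ge0$, then
\begin{equation}\label{eq:count}
 |\{V\in\mathcal V:T\subseteq V\}|\le e^{2\varepsilon pNu}.
\end{equation}
Indeed, by~\eqref{eq:escape}, $T$ and $u$ independent samples from $\sigma$
span any given one of these spaces with probability at least
$e^{-2\varepsilon pNu}$.

Let $m=\lfloor(N-|K|)/2\rfloor\ge N/3$, and choose disjoint sets
$R_1,R_2\subseteq[N]\setminus K$ of size $m$. Let $D=B_{R_1\times R_2}$, and
let $Z(t)$ have independent entries with laws $\mu_{D_{ij},t}$.
Lemmas~\ref{lem:block-corank} and~\ref{lem:gain} hold for $Z(t)$, by
conditioning on the multipliers $c_{D_{ij}}$ and averaging.
Let $H$ be the symmetric $N\times N$ matrix with
$H_{R_1\times R_2}=Z(t_1)$, $H_{R_2\times R_1}=Z(t_1)^T$, and all other
entries zero. Blocks of this shape appear in~\cite{CJMS,CJMSLeast}, and the
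use of one such matrix for all $V$ is taken from~\cite[Lemma~4.3]{LYY}.

Fix $V\in\mathcal V$. Let the columns of $\Theta$ be a basis of $V^\perp$,
and let $\Theta_1,\Theta_2$ be its row blocks indexed by $R_1,R_2$.
At most $|K|+1\le\delta N/2$ indices lie outside $R_1\cup R_2$.
Since $V$ is spread, one of $\Theta_1,\Theta_2$ has rank at least $\ell/4$,
and one of them has at least $\delta N/4$ nonzero rows.
If $B\cL^\perp=V$, then $\Theta^TBf_j=0$ for all $j\in R_1\cup R_2$.
Once the entries of $B$ outside $D$ and $D^T$ are fixed, these equations
prescribe $D\Theta_2$ and $D^T\Theta_1$.
We have $L^2e^{-t_1\delta N/8}\le1/L$, so Lemmas~\ref{lem:comparison}
and~\ref{lem:gain} give
\begin{equation}\label{eq:one-space}
\begin{aligned}
 \Prob[B\cL^\perp=V\mid F]
 &\le\Prob[Z(p/2)\Theta_2=0,\ Z(p/2)^T\Theta_1=0]\\
 &\le e^{-p\ell m/40}\,128^{-m}\,\Prob[V_H\subseteq V].
\end{aligned}
\end{equation}

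Let $h=\corank(Z(t_1))$. For $j\in K\setminus K_0$, the vectors $f_j$ are
supported on $K$, so the restrictions of the $Bf_j$ to $K$ are linearly
independent. The columns of $H$ vanish on $K$. Hence
$\dim(S+V_H)=|K|-\ell+2(m-h)$, and $S+V_H$ has codimension $\ell+u$ with
$0\le u\le2h+1$. By~\eqref{eq:count} and Lemma~\ref{lem:block-corank},
\[
 \sum_{V\in\mathcal V}\Prob[V_H\subseteq V]
 \le\sum_{h=0}^m8^me^{-t_1mh/16}e^{2\varepsilon pN(2h+1)}
 \le16^me^{2\varepsilon pN},
\]
where we used $4\varepsilon pN\le t_1m/16$.
Sum~\eqref{eq:one-space} over $\mathcal V$, and use $8^{-m}\le2^{-N}$.
This gives
\[
 \Prob[B\cL^\perp\in\mathcal V\mid F]
 \le2^{-N}e^{2\varepsilon pN-pN\ell/120}\le2^{-N}e^{-pN\ell/200}.
\]
Averaging over $F$ and summing over the at most $2^N$ sets $K$ yields
$\Prob[\mathcal E]\le e^{-pN\ell/200}$.
\end{proof}

\end{document}
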